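\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\CP}{{\mathbb C\mathbb P}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\FS}{{\operatorname{FS}}}
\newcommand{\scal}{\mathcal S}
\newcommand{\ecal}{\mathcal E}
\newcommand{\ncal}{\mathcal N}
\newcommand{\ucal}{\mathcal U}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\kahler}{K\"ahler }
\renewcommand{\phi}{\varphi}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\title[A spectral Bertini theorem]{A spectral Bertini theorem for random zeros on projective varieties}
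\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We show that a random linear section of an arbitrary projective variety of degree $d$ inherits the low Laplace spectrum of the variety. With high probability the numbers $\dim/\la_j$ for the two spaces agree, for all $j$ at once, up to a logarithmic error whose constant depends only on the dimension. The order $\log d$ of the error is optimal. It follows that the spectra of random zero sets are self-averaging for arbitrary Gaussian measures on very ample linear systems. In particular, for polynomials orthonormalized on a regular compact set $K\subset\C^m$, the spectra of the zero sets almost surely converge to a limit determined by $K$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the intrinsic geometry that a random zero set inherits from the space containing it. The position of such a set is well understood. Shiffman and Zelditch \cite{SZ} proved that the zeros of Gaussian sections of high powers of a positive line bundle become equidistributed, and Bloom and Shiffman \cite{BS} found the expected distribution for polynomials orthonormalized on a compact set. Shiffman \cite{Sh} then showed that self-averaging requires no information about the ensemble. He bounded the variance of the zero current with a constant depending only on the dimension, and concluded that convergence in the mean always implies almost sure convergence.

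The zero current does not record how well the zero set is connected, since a smooth curve can be as close as we like to a union of lines. Connectedness is guaranteed by Bertini's theorem, and it is measured by the eigenvalues of the Laplacian. Upper bounds for these eigenvalues go back to Bourguignon, Li and Yau \cite{BLY}; for instance, $\la_1\le6$ for every smooth plane curve. Small eigenvalues in a fixed one-parameter degeneration are studied in \cite{Yo,DY,Cao}. For random zero sets in the standard ensemble of degree $N$, Ancona and Gayet \cite{AG} proved a bound of the form $\la_1\ge\exp(-N^c)$ and asked whether a polynomial bound holds. Their method uses curvature estimates, which are not available for general ensembles or varieties.

We prove that the spectrum is self-averaging with the same universality as the zero current in \cite{Sh}. For a compact \kahler manifold $(M,\om)$ of dimension $m$, let $0=\la_0<\la_1\le\cdots$ be the eigenvalues of the Laplace--Beltrami operator of the metric with \kahler form $\pi\om$, and set
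$$\rho_j(M,\om):=\frac{4m}{\la_j(M,\om)}\;,\qquad j\ge1\;.$$
The Fubini--Study form $\om_\FS$ is normalized to represent the hyperplane class, so that $\la_1(\CP^n)=4(n+1)$. For an irreducible variety $X\subset\CP^n$, we define $\la_j(X)$ and $\rho_j(X)$ in the same way from the Friedrichs Laplacian of $\om_\FS$ on the regular locus, as in \cite{LT}. Our main result is the following.

\begin{theo}\label{main} Let $X\subset\CP^n$ be an irreducible variety of dimension $m\ge2$ and degree $d$. Let $1\le k\le m-1$, and let $Z$ be the set of common zeros on $X$ of $k$ independent standard complex Gaussian linear forms. For $0<\de<1$, with probability at least $1-\de$ we have
$$-C_m\log\frac{2d}\de\ \le\ \rho_j(Z)-\rho_j(X)\ \le\ C_m\log\Big(\frac{2d}\de+\rho_j(X)\Big)\qquad\mbox{for all }j\ge1\;,$$
where $C_m$ depends only on $m$.
\end{theo}

Thus $\la_j(Z)$ is close to $\frac{m-k}m\la_j(X)$, in the sense of ratios, whenever $\la_j(X)\log (2d/\de)$ is small. In all cases
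$$\la_1(Z)\ge c_m\min\Big\{\la_1(X),\ \frac1{\log(2d/\de)}\Big\}\;,$$
which is a quantitative form of Bertini's irreducibility theorem. The variety may be singular, or smooth and arbitrarily close to a reducible one, and the constant does not depend on $n$. One may compare the theorem with the spectral sparsification of graphs by random sampling \cite{SS}, where a logarithm also appears. Here the logarithm cannot be removed:

\begin{theo}\label{sharp} There are constants $c,C>0$ and smooth projective surfaces $X$ of degrees $d\to\infty$ with $\rho_1(X)\le C$, whose random hyperplane sections satisfy $\rho_1(Z)\ge c\log d$ with probability tending to $1$.
\end{theo}

We now turn to sequences of ensembles. Let $L\to M$ be a holomorphic line bundle over a projective manifold of dimension $m$. For each $N$, let $\scal_N\subset H^0(M,L^N)$ be a base point free subspace whose Kodaira map $\Phi_N$ is birational onto its image. Give $\scal_N$ an \emph{arbitrary} Hermitian inner product and the associated Gaussian measure. The expected normalized zero current of one section is the semi-positive form
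$$\ga_N:=\frac1N\Phi_N^*\om_\FS\;.$$
Let $Z_N$ be the zero set of $k\le m-1$ independent random sections in $\scal_N$. The numbers $\rho_j$ are defined for semi-positive forms in \S\ref{s-pot}.

\begin{theo}\label{ensembles} Almost surely, for all large $N$ and all $j\ge1$,
$$\big|\rho_j(Z_N,\ga_N)-\rho_j(M,\ga_N)\big|\le\frac{C_m}N\log\big(N+\rho_j(M,\ga_N)\big)\;.$$
\end{theo}

Convergence of the Bergman potentials therefore implies convergence of the spectra:

\begin{cor}\label{convergence} Let $\om$ be a \kahler form in $c_1(L)$, and write $\ga_N=\om+dd^c\phi_N$.
\begin{enumerate}
\item[(a)] If $\phi_N\to\phi$ uniformly, there are numbers $\rho_j(T)\in(0,\infty)$, depending only on the current $T=\om+dd^c\phi$, such that almost surely $\rho_j(Z_N,\ga_N)\to\rho_j(T)$ uniformly in $j$.
\item[(b)] If the oscillations $\osc\phi_N$ are bounded, then almost surely
$$\sup_j\big|\rho_j(Z_N,\om)-\rho_j(M,\om)\big|\le6m\osc\phi_N+O\Big(\frac{\log N}N\Big)\;.$$
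In particular, $\liminf\la_1(Z_N,\om)>0$.
\end{enumerate}
\end{cor}

Our first application is to the ensembles of \cite{BS,Sh}. Let $K\subset\C^m$ be a regular compact set, so that its pluricomplex Green function $V_K$ is continuous. Let $\nu$ be a probability measure on $K$ with the Bernstein--Markov property: for each $\ep>0$, all polynomials satisfy $\sup_K|p|\le C_\ep e^{\ep\deg p}\|p\|_{L^2(\nu)}$.

\begin{theo}\label{compact} Give the polynomials of degree $\le N$ the Gaussian measure induced by $L^2(\nu)$, and let $Z_N\subset\CP^m$ be the zero set of $k\le m-1$ independent ones. Let $T_K$ be the extension to $\CP^m$ of $\frac i\pi\partial\bar\partial V_K$. Then almost surely
$$\la_j(Z_N,\ga_N)\to\frac{4(m-k)}{\rho_j(T_K)}\quad\mbox{for all }j\ge1\;,\qquad \liminf_{N\to\infty}\la_1(Z_N,\om_\FS)>0\;.$$
\end{theo}

The limits do not depend on $\nu$. The theorem covers, for example, the Kac ensembles in several variables, whose expected zero currents have singular limits.

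The second application is to the $L^2$ ensembles of an ample line bundle with a smooth metric whose curvature need not be positive. Berman \cite{Be} showed that the potentials $\phi_N$ converge uniformly in this case, so both parts of Corollary \ref{convergence} apply. If the curvature is a \kahler form $\om$ and we integrate against $\om^m$, then $\osc\phi_N=O(N^{-2})$ by \cite{Ze}, and (b) gives $\rho_j(Z_N,\om)=\rho_j(M,\om)+O(\log N/N)$. This special case answers the question of \cite{AG}; for plane curves it reads $\la_1=6-O(\log N/N)$.

The two inequalities of Theorem \ref{main} have different proofs. In \S\ref{s-restr} we restrict eigenfunctions from $X$ to $Z$, using an operator version of the Poincar\'e--Lelong argument of \cite{SZ,Sh}. The harder task is to extend eigenfunctions from $Z$ to $X$, since we have no control of a tubular neighborhood of $Z$. The restriction estimate reduces this task to the case where $Z$ is a curve. In \S\ref{s-ext} we represent $X$ as a branched covering of $\CP^m$ and deform the metric so that the volume concentrates near $Z$. By \S\ref{s-pot}, this changes $\rho_j$ by at most a multiple of the logarithm of the deformation parameter. We show that a parameter polynomial in $d$ and $\rho_j$ already makes the covering nearly a cone over $Z$, however close together its branches are.

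\section{Eigenvalues and \kahler potentials}\label{s-pot}

We use $dd^c=\frac i{2\pi}\partial\bar\partial$. In \S\S\ref{s-pot}--\ref{s-ext}, the letters $C,c$ denote positive constants depending only on $m$, unless we say otherwise.

Let $M$ be a compact connected \kahler manifold of dimension $m\ge1$. We call a smooth closed $(1,1)$-form $\om\ge0$ \emph{admissible} if it is positive outside a proper analytic subset. For real Lipschitz functions $f$, let
$$\ecal_\om(f)=\int_Mdf\wedge d^cf\wedge\om^{m-1}\;,\qquad\ncal_\om(f)=\int_Mf^2\om^m\;,$$
and define
\begin{equation}\label{minmax}\rho_j(M,\om)=\sup_{\dim V=j+1}\ \inf_{0\ne f\in V}\frac{\ncal_\om(f)}{\ecal_\om(f)}\;.\end{equation}
For \kahler forms this agrees with the earlier definition, by the min-max principle. Note that $\rho_j(M,t\om)=t\rho_j(M,\om)$.

A proper analytic subset has zero capacity: there are cutoff functions vanishing near it that tend to $1$ in $W^{1,2}$. So in \eqref{minmax} we may require the functions to vanish near any given proper analytic subset. It follows that $\rho_j(X)=\rho_j(M,\sigma^*\om_\FS)$ for every birational morphism $\sigma$ from a projective manifold $M$ onto a variety $X\subset\CP^n$.

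We shall use two known results. The first is the heat kernel comparison of Li and Tian \cite{LT}: on the diagonal, the heat kernel of an $m$-dimensional subvariety of $\CP^n$ is at most that of $\CP^m$. Taking the trace at time $1$, we obtain for $X$ of degree $d$
\begin{equation}\label{count}\#\{j:\rho_j(X)\ge\tfrac12\}\le Cd\;.\end{equation}
The second is a Sobolev inequality of Guo, Phong, Song and Sturm \cite{GPSS}. Let $\om$ be admissible, let $\om_0$ be K\"ahler, and put $\om_\eta=\om+\eta\om_0$ for $0<\eta\le1$. These forms have bounded classes, and their volume forms lie between $\om^m$ and a fixed multiple of $\om_0^m$. For such a family there are $q>1$ and $C'$, independent of $\eta$, with
\begin{equation}\label{sobolev}\Big(\int_M|f-\bar f|^{2q}\om_\eta^m\Big)^{1/q}\le C'\,\ecal_{\om_\eta}(f)\;,\end{equation}
where $\bar f$ is the mean of $f$ for $\om_\eta^m$. (For $m=1$ this follows from the usual Sobolev inequality.) We need \eqref{sobolev} only to pass to a limit, and $C'$ will not enter our estimates.

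\begin{lem}\label{approx} There are numbers $\kappa_\eta$, tending to $0$ with $\eta$, such that
\begin{equation}\label{mass}\ncal_\om(f)\ge\ncal_{\om_\eta}(f)-\kappa_\eta\big(\ncal_{\om_\eta}(f)+\ecal_{\om_\eta}(f)\big)\end{equation}
for all $f$. Moreover $\rho_j(M,\om_\eta)\to\rho_j(M,\om)<\infty$.
\end{lem}

\begin{proof} The positive measure $\om_\eta^m-\om^m$ is at most $\om_\eta^m$ and has mass $O(\eta)$. So \eqref{mass} follows from H\"older's inequality and \eqref{sobolev}. Since $\ecal_\om\le\ecal_{\om_\eta}$, testing \eqref{minmax} on the first $j+1$ eigenfunctions of $\om_\eta$ gives
$$\rho_j(M,\om)\ge(1-\kappa_\eta)\rho_j(M,\om_\eta)-\kappa_\eta\;.$$
Testing on fixed spaces $V$ gives $\rho_j(M,\om)\le\liminf\rho_j(M,\om_\eta)$, which is finite by \eqref{sobolev}.
\end{proof}

Suppose now that $\om$ is K\"ahler. For smooth real $f$, define
$$|\nabla f|^2\,\om^m=df\wedge d^cf\wedge\om^{m-1}\;,\qquad(\Box f)\,\om^m=-dd^cf\wedge\om^{m-1}\;.$$
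The nonzero eigenvalues of $\Box$ are $\mu_j=1/\rho_j$. Let $Hf=\frac1m(\sum a_i^2)^{1/2}$, where the $a_i$ are the eigenvalues of $dd^cf$ with respect to $\om$. For $m\ge2$ we have pointwise
$$(dd^cf)^2\wedge\om^{m-2}=\tfrac m{m-1}\big((\Box f)^2-(Hf)^2\big)\,\om^m\;.$$
The left side is exact, so
\begin{equation}\label{hodge}\ncal_\om(Hf)=\ncal_\om(\Box f)\;.\end{equation}
Since $dd^c(df\wedge d^cf)=-(dd^cf)^2$, we have for every $\psi\in L^1(M)$
\begin{align}\label{dE}\int_Mdf\wedge d^cf\wedge dd^c\psi\wedge\om^{m-2}&=\frac m{m-1}\int_M\psi\,\big((Hf)^2-(\Box f)^2\big)\,\om^m\;,\\
\label{dN}\int_Mf^2\,dd^c\psi\wedge\om^{m-1}&=2\int_M\psi\,\big(|\nabla f|^2-f\Box f\big)\,\om^m\;.\end{align}

The next proposition is an integrated form of the first variation formula of Apostolov, Jakobson and Kokarev \cite{AJK}. For Riemann surfaces, comparisons of this kind were obtained by Liu \cite{Liu}.

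\begin{prop}\label{lip} If $\om$ and $\om'=\om+dd^c\phi$ are admissible, with $\phi$ smooth, then
$$|\rho_j(M,\om')-\rho_j(M,\om)|\le3m\osc\phi\qquad\mbox{for all }j\ge1\;.$$
\end{prop}

\begin{proof} By Lemma \ref{approx}, we may assume that both forms are K\"ahler. Let $A=\osc\phi$ and $\om(t)=\om+t\,dd^c\phi$. Fix $t\in[0,1)$, let $\mu=\mu_j(\om(t))$, and let $V$ be spanned by the first $j+1$ eigenfunctions of $\om(t)$. If $f\in V$ and $\ncal(f)=1$, then $\ecal(f)\le\mu$ and $\ncal(\Box f)\le\mu^2$.

The $t$-derivatives of $\ecal(f)$ and $\ncal(f)$ are $m-1$ times \eqref{dE} and $m$ times \eqref{dN}, with $\psi=\phi$. (The first is zero if $m=1$.) We may subtract a constant from $\phi$ so that $|\phi|\le A/2$. By \eqref{hodge}, the two derivatives are then bounded in absolute value by $mA\mu^2$ and $2mA\mu$. Using $V$ as a test space, we get
$$\mu_j(\om(t+h))\le\mu+3mA\mu^2h+O(h^2)\qquad(h\to0^+)\;.$$
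Thus the continuous function $t\mapsto\rho_j(M,\om(t))$ has lower right derivative at least $-3mA$ everywhere. Hence $\rho_j(M,\om')\ge\rho_j(M,\om)-3mA$, and we conclude by symmetry.
\end{proof}

\section{The restriction estimate}\label{s-restr}

Let $X\subset\CP^n$ be irreducible, of dimension $m\ge2$ and degree $d$. We fix a resolution $M\to X$ that is an isomorphism over the regular locus, and we let $\om$ be the pull-back of $\om_\FS$. By Bertini's theorem, almost every linear section of positive dimension is irreducible of degree $d$, and its preimage in $M$ is a resolution of it. We use the same letter for the section and its preimage. We write $D=2d/\de$.

\begin{prop}\label{restr} If $Z$ is the zero set on $X$ of a Gaussian linear form $s$, then with probability at least $1-\de$,
$$\rho_j(Z)\ge\rho_j(X)-C\log D\qquad\mbox{for all }j\ge1\;.$$
\end{prop}

\begin{proof} Let $\psi=\log(|s(x)|^2/|x|^2)$. By the Poincar\'e--Lelong formula, $[Z]=\om+dd^c\psi$ on $M$. At each point $e^\psi$ is a standard exponential variable, so
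\begin{equation}\label{tail}\E\,(|\psi|-A)_+\le2e^{-A}\qquad(A\ge0)\;.\end{equation}

Fix a small $\eta>0$, and let $\ecal,\ncal,\Box,H$ refer to $\om_\eta$. Let $e_0,\dots,e_J$ be the orthonormal eigenfunctions of $\Box$ with eigenvalues $\mu_i\le1$. By \eqref{count} and Lemma \ref{approx}, $J+1\le Cd$ when $\eta$ is small. Put
$$W=\sum_{i=0}^Je_i^2+\sum_{i=1}^J\frac{|\nabla e_i|^2}{\mu_i}+\sum_{i=1}^J\frac{(He_i)^2}{\mu_i^2}\;.$$
By \eqref{hodge}, $\int W\om_\eta^m\le3(J+1)$. For $f$ in the span of the $e_i$, the Cauchy--Schwarz inequality gives the pointwise bounds
$$f^2\le W\ncal(f)\;,\qquad|\nabla f|^2\le W\ecal(f)\;,\qquad(Hf)^2,\ (\Box f)^2\le W\ncal(\Box f)\;.$$
Choose $A=C\log D$ with $6(J+1)e^{-A}\le\de$. By \eqref{tail} and Markov's inequality, with probability at least $1-\de$ we have
$$\int_M(|\psi|-A)_+\,W\,\om_\eta^m\le1\;.$$
On this event, inserting the weight $|\psi|$ in the integral of $f^2$, $|\nabla f|^2$, $(Hf)^2$ or $(\Box f)^2$ multiplies the integral by at most $A+1$. This holds for all such $f$ simultaneously.

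Let $1\le j\le J$, $\mu=\mu_j$ and $A'=4(A+1)$. Let $f$ lie in the span of $e_0,\dots,e_j$, with $\ncal(f)=1$. Since $\om\le\om_\eta$, formulas \eqref{dE}, \eqref{dN} and \eqref{mass} give
$$\int_Zdf\wedge d^cf\wedge\om_\eta^{m-2}\le\mu+A'\mu^2\;,\qquad\int_Zf^2\om_\eta^{m-1}\ge1-2\kappa_\eta-A'\mu\;.$$
If the last bound is positive, restriction to $Z$ is injective on this span, and \eqref{minmax} yields
$$\rho_j(Z,\om_\eta)\ge(1-2\kappa_\eta)\,\rho_j(M,\om_\eta)-2A'\;.$$
If the bound is not positive, or if $j>J$, this inequality is trivial because its right side is negative.

Now let $\eta\to0$ along a sequence. With probability at least $1-\de$, infinitely many of the corresponding events occur. Lemma \ref{approx}, applied to $M$ and to $Z$, completes the proof.
\end{proof}

\section{The extension estimate}\label{s-ext}

We keep the notation of \S\ref{s-restr}, and prove the reverse inequality for curves.

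\begin{prop}\label{ext} If $\Gamma$ is the zero set on $X$ of $m-1$ independent Gaussian linear forms, then with probability at least $1-\de$,
$$\rho_j(X)\ge\rho_j(\Gamma)-C\log\big(D+\rho_j(\Gamma)\big)\qquad\mbox{for all }j\ge1\;.$$
\end{prop}

We may assume that $X$ spans $\CP^n$, so that $n+1\le d+m$. Let $G$ and $T$ be independent standard Gaussian matrices of sizes $(m+1)\times(n+1)$ and $(m+1)\times(m+1)$. Write
$$T^{-1}Gx=(z,w)\;,\qquad z=(z_0,z_1)\in\C^2\;,\quad w\in\C^{m-1}\;.$$
The law of the subspace $\{w=0\}\subset\C^{n+1}$ is unitarily invariant. We may therefore take $\Gamma=X\cap\{w=0\}$.

\begin{lem}\label{proj} With probability at least $1-\de/2$, we have $D^{-C}\le|Gx|/|x|\le D^C$ for all $[x]\in X$.
\end{lem}

\begin{proof} With probability at least $1-\de/4$, we have $\|G\|\le R$, where $R^2=4(m+1)(n+1)/\de$. Suppose in addition that $|Gx|/|x|\le t<1$ at some point of $X$. Then $|Gx|/|x|\le2t$ on the ball of radius $t/R$ in the affine chart centered at that point. By Lelong's volume bound, the part of $X$ in this ball has $\om^m$-measure at least $c(t/R)^{2m}$. On the other hand, the expected measure of $X\cap\{|Gx|\le2t|x|\}$ is at most $d(4t^2)^{m+1}$. So this event has probability at most $CdR^{2m}t^2$, which is below $\de/4$ for $t=D^{-C}$.
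\end{proof}

Fix $G$ as in the lemma. Then $[x]\mapsto[Gx]$ is a finite map $X\to\CP^m$ of degree $d$. There is a square-free homogeneous polynomial $P$, of degree $1\le b\le d^2$, such that over $\{P\ne0\}$ the variety $X$ is smooth and the map is an unramified covering. Indeed, a linear form that separates the points of a general fiber maps $X$ finitely and birationally onto a hypersurface in $\CP^{m+1}$. This hypersurface is given by a monic equation of degree $d$ in the new variable, and we take the square-free part of its discriminant. (If $d=1$, any linear $P$ will do.)

The zeros of $P$ on a random line may be arbitrarily close to each other. The next lemma shows that their \emph{ratios of differences} nevertheless vary slowly with the line.

\begin{lem}\label{roots} There is a number $1\le K\le D^C$ such that, with probability at least $1-\de/2$ in $T$, the following hold.
\begin{enumerate}
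\item[(i)] $\|T\|\le K$ and $\|T^{-1}\|\le K$.
\item[(ii)] $P(T(z_0,1,u))\ne0$ whenever $|z_0|\le1/K$ and $|u|\le1/K$.
\item[(iii)] For $u\in\C^{m-1}$ with $|u|\le1/K$, the polynomial $\zeta\mapsto P(T(1,\zeta,u))$ has $b$ distinct roots $a_i(u)$. They are holomorphic in $u$, and
$$|a_i|\le K\;,\qquad|\nabla a_i|\le K\;,\qquad|\nabla\log(a_i-a_l)|\le K\quad(i\ne l)\;.$$
\end{enumerate}
\end{lem}

\begin{proof} We first recall a tube estimate. If $\Sigma\subset\C^r$ is an algebraic hypersurface of degree $q$ and $0<\tau<1$, then its $\tau$-neighborhood has Gaussian measure at most $C_rq\tau^2$. To see this, note that $\Sigma$ has volume at least $c_r\tau^{2r-2}$ in the ball of radius $2\tau$ about each point of the neighborhood. Integrate this against the Gaussian measure, and use that $\Sigma$ has volume at most $C_rqR^{2r-2}$ in a ball of radius $R$.

Let $t_0,\dots,t_m$ be the columns of $T$. Since $P$ is square-free,
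$$P(t_1)\cdot\operatorname{Disc}_\zeta P(t_0+\zeta t_1)$$
is a nonzero polynomial in $(t_0,t_1)$, of degree at most $2b^2$. Apply the tube estimate to it and to $\det T$, with $\tau=c\de/b$. With probability at least $1-\de/2$, this polynomial has no zero within distance $\tau$ of $(t_0,t_1)$, and $\|T\|,\|T^{-1}\|\le1/\tau$.

On this event $P(t_1+y)\ne0$ for $|y|<\tau$. Also, the roots $a_i(y)$ of $\zeta\mapsto P(t_0+y+\zeta t_1)$ are $b$ distinct holomorphic functions on the ball $|y|<\tau$ in $\C^{m+1}$. If $|\zeta|>2/\tau^2$, then $|t_0+y|/|\zeta|<\tau$, so $\zeta$ is not a root. Hence $|a_i|\le2/\tau^2$, and $|\nabla a_i|\le C/\tau^3$ for $|y|\le\tau/2$.

Restrict $g=a_i-a_l$ to a disc $y=y_0+\sigma y_1$, $|\sigma|<\tau/2$, where $|y_0|\le\tau/2$ and $|y_1|=1$. Suppose that it is not constant there, and put $Q(\sigma,\zeta)=P(t_0+y+\zeta t_1)$. If $g(\sigma)=\beta$, then $(\sigma,a_l(\sigma))$ is a common zero of $Q(\sigma,\zeta)$ and $Q(\sigma,\zeta+\beta)$. It is isolated, since near it the two zero sets are the graphs of $a_l$ and $a_i-\beta$. By B\'ezout's theorem, $g$ takes each value at most $b^2$ times on the disc.

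As $g$ has no zeros, $\log g$ is holomorphic, and its image cannot contain $b^2+1$ points that are congruent modulo $2\pi i$. So the image contains no disc of radius $\pi(b^2+1)$. Bloch's theorem gives $|(\log g)'(0)|\le Cb^2/\tau$. (This is a form of the classical estimate for multivalent functions without zeros; see \cite{Hay}.)

Finally, substitute $y=T(0,0,u)$ and take $K=Cb^2\tau^{-4}$.
\end{proof}

Fix $T$ as in Lemma \ref{roots}. For $0<\ep<1$, consider the map
$$\pi_\ep=[z:w/\ep]:M\to\CP^m\;.$$
We use homogeneous coordinates $[z:v]$ on the target, and we write $\Om$ for its Fubini--Study form. The map $\pi_\ep$ is an unramified covering outside
$$B_\ep=\{P(T(z,\ep v))=0\}\;.$$
We compare $B_\ep$ with the cone $B_0=\{P(T(z,0))=0\}$. Let $R\ge K$ be larger than a suitable constant, and set $\ep=R^{-14}$. In the chart $[1:\zeta:v]$, let $\mathcal Q$ be the box $|\zeta|\le2K$, $|v|\le3KR$, and put
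$$\ucal=\mathcal Q\cup\{[z:v]:|v|\le R|z|\}\;.$$
Every point of $\ucal$ with $|\zeta|\le2K$ lies in $\mathcal Q$. The following lemma is a Lipschitz version of Whitney's interpolation between the roots of a polynomial (cf.\ \cite{PP}).

\begin{lem}\label{straight} There is a homeomorphism $\Psi$ of $\ucal$ that is the identity on the line $\ell=\{v=0\}$, maps $B_\ep\cap\ucal$ onto $B_0\cap\ucal$, and is locally $(1+C/R)$-bi-Lipschitz for $\Om$ in the interior of $\ucal$.
\end{lem}

\begin{proof} For $|v|\le3KR$, put $\alpha_i(v)=a_i(\ep v)$. Let $\kappa=3R^{-11}$, so that $K\ep|v|\le\kappa$. By Lemma \ref{roots}(iii), each $\alpha_i$ is $K\ep$-Lipschitz and
\begin{equation}\label{ratio}\big|\big(\alpha_i(v)-\alpha_i(0)\big)-\big(\alpha_l(v)-\alpha_l(0)\big)\big|\le2\kappa\,|\alpha_i(v)-\alpha_l(v)|\;.\end{equation}
Define a function $h$ on the graphs of the $\alpha_i$ by
$$h(\alpha_i(v),v)=\alpha_i(v)-\alpha_i(0)\;,$$
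and set $h=0$ on $\{v=0\}$ and on $\{|\zeta|\ge2K\}$.

This function is $C\kappa$-Lipschitz for the Euclidean distance. For two points on the graphs, we first slide one of them along its graph to the value of $v$ of the other, and then use \eqref{ratio}. For a point on a graph and a point of $\{v=0\}$, we use $|h|\le K\ep|v|$. For a point on a graph and a point of $\{|\zeta|\ge2K\}$, we use $|h|\le\kappa$ and the fact that their distance is at least $1$. Extend $h$ to a $C\kappa$-Lipschitz function on $\C^m$ by Kirszbraun's theorem, and let
$$\Psi(\zeta,v)=(\zeta-h(\zeta,v),\,v)\;.$$
For each $v$, this is a homeomorphism of the $\zeta$-plane that fixes $\{|\zeta|\ge2K\}$ pointwise and sends $\alpha_i(v)$ to $\alpha_i(0)$. So it is a homeomorphism of $\mathcal Q$, which we extend by the identity to $\ucal$. By Lemma \ref{roots}(ii), neither $B_\ep$ nor $B_0$ meets $\ucal\sm\mathcal Q$.

On $\mathcal Q$ we have $D\Psi=I+O(\kappa)$ almost everywhere, and $|h|\le C\kappa R^2$. The coefficients of $\Om$ and their derivatives are bounded, and on $\mathcal Q$ the form $\Om$ is at least $cR^{-8}$ times the Euclidean form. The relative distortion is therefore at most $C\kappa R^{10}\le C/R$.
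\end{proof}

\noindent{\it Proof of Proposition \ref{ext}:\/} We work on the event of Lemmas \ref{proj} and \ref{roots}. There the function $\log\big((|z|^2+|w|^2)/|x|^2\big)$ has oscillation at most $C\log D$ on $M$. The forms $\Om_\ep=\pi_\ep^*\Om$ on $M$ and $\theta=dd^c\log|z|^2$ on $\Gamma$ are admissible. Fix $j$ and let $\rho=\rho_j(\Gamma,\theta)$. Proposition \ref{lip} gives
\begin{equation}\label{change}|\rho-\rho_j(\Gamma)|\le C\log D\;,\qquad|\rho_j(M,\Om_\ep)-\rho_j(X)|\le C\log(D/\ep)\;.\end{equation}
If $\rho\le2$ there is nothing more to prove. Otherwise, we claim that for $R=CK\rho^2$ and $\ep=R^{-14}$,
\begin{equation}\label{claim}\rho_j(M,\Om_\ep)\ge\rho-2\;.\end{equation}
Since $\log(1/\ep)\le C\log(D+\rho_j(\Gamma))$, the proposition follows from \eqref{change} and \eqref{claim}.

To prove \eqref{claim}, let $\Gamma^\circ\subset\Gamma$ be the part lying over $\ell\sm B_0$. The projection $p[z:v]=[z:0]$ is a deformation retraction of $\ucal\sm B_0$ onto $\ell\sm B_0$. Let $Y=\pi_\ep^{-1}(\ucal\sm B_\ep)$. By Lemma \ref{straight},
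$$\Psi\circ\pi_\ep:Y\to\ucal\sm B_0$$
is a covering whose restriction over $\ell\sm B_0$ is $\Gamma^\circ$. By the homotopy invariance of coverings, it is isomorphic to the pull-back $Y_0=p^*\Gamma^\circ$. If we give both spaces the metrics lifted from $\Om$, the resulting homeomorphism $Y\to Y_0$ is locally $(1+C/R)$-bi-Lipschitz over the interior of $\ucal$.

As $\Gamma\sm\Gamma^\circ$ is finite, there is a $(j+1)$-dimensional space $V$ of Lipschitz functions with compact support in $\Gamma^\circ$ on which $\ncal_\theta\ge(\rho-1)\ecal_\theta$. Let $\chi=\chi_0(|v|/R|z|)$, where $0\le\chi_0\le1$ is a fixed smooth function equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. Then $|\nabla\chi|\le CR$, and $\chi=1$ outside the $C/R$-neighborhood of the subspace $\{z=0\}$. This subspace has complex codimension $2$, so
$$c_1:=\int_{\CP^m}\chi^2\Om^m\ge1-CR^{-4}\;,\qquad c_2:=\int_{\CP^m}d\chi\wedge d^c\chi\wedge\Om^{m-1}\le CR^{-2}\;.$$
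Both integrands are invariant under the action of $U(2)$ on $z$. Their push-forwards by $p$ are therefore $c_1\Om|_\ell$ and $c_2\Om|_\ell$. Also, $\Om^{m-1}$ has mass $1$ on each fiber of $p$. For $f\in V$, regarded as a function on $Y_0$, we obtain
$$\ncal(\chi f)=c_1\ncal_\theta(f)\;,\qquad\ecal(\chi f)^{1/2}\le\ecal_\theta(f)^{1/2}+\big(c_2\,\ncal_\theta(f)\big)^{1/2}\;.$$

The function $\chi f$ has compact support over the interior of $\ucal\sm B_0$. Transport it to $Y$ and extend it by zero to a Lipschitz function $F$ on $M$. The map $f\mapsto F$ is linear and injective, and
$$\frac{\ncal_{\Om_\ep}(F)}{\ecal_{\Om_\ep}(F)}\ge\Big(1-\frac CR\Big)\frac{\rho-1}{(1+C\sqrt\rho/R)^2}\ge\rho-2\;.$$
This proves \eqref{claim}. The event on which we worked does not depend on $j$. \qed

\section{Eigenvalues of linear sections}

\noindent{\it Proof of Theorem \ref{main}:\/} Take $m-1$ independent Gaussian linear forms, and let $Z_i$ be the zero set on $X$ of the first $i$ of them. Thus
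$$X=Z_0\supset Z_1\supset\dots\supset Z_{m-1}=\Gamma\;,\qquad Z=Z_k\;.$$
Apply Proposition \ref{restr} conditionally to each pair $Z_i\supset Z_{i+1}$, and Proposition \ref{ext} to $X\supset\Gamma$, each time with $\de/m$ in place of $\de$. With probability at least $1-\de$, we have for all $j$
$$\rho_j(X)-C\log D\le\rho_j(Z)\le\rho_j(\Gamma)+C\log D\;,$$
$$\rho_j(\Gamma)\le\rho_j(X)+C\log\big(D+\rho_j(\Gamma)\big)\;.$$
The last inequality implies $D+\rho_j(\Gamma)\le2\big(D+\rho_j(X)\big)+C$. Since $D\ge2$, we may replace $\rho_j(\Gamma)$ by $\rho_j(X)$ inside the logarithm. \qed

\bigskip\noindent{\it Proof of Theorem \ref{sharp}:\/} Fix a compact hyperbolic surface, and let $\Sigma$ run through a sequence of connected unramified coverings of it, with degrees tending to infinity and $\la_1$ bounded below. Such a sequence exists by \cite{MNP}, for example. Constants in this proof are independent of $\Sigma$.

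Give $\scal=H^0(\Sigma,K_\Sigma^q)$ the hyperbolic $L^2$ inner product, where $q$ is large and fixed. The injectivity radius of $\Sigma$ is bounded below. So about each point $x$ we can take a coordinate disc $|\zeta|<1$ of fixed hyperbolic radius, with a holomorphic frame, by transporting one model from the hyperbolic plane. Let $J_x:\scal\to\C^2$ assign to a section its value and derivative at $x$. Cauchy's estimates and H\"ormander's $L^2$ estimate give
$$cI\le J_xJ_x^*\le CI\;,\qquad\int_\Sigma|J_ys|^2dy\le C\|s\|^2\;.$$
In particular, the Bergman density of $\scal$ is bounded above and below. By Proposition \ref{lip}, the curve $\Sigma$ embedded by $\scal$ satisfies $\rho_1(\Sigma)\le C$.

Let $X=\Sigma\times\CP^1$ in the Segre embedding. Its metric is a product, so $\rho_1(X)\le C$, and its degree $d$ is proportional to the area of $\Sigma$. A random hyperplane section is $Z=\{y_0s_0+y_1s_1=0\}$, where $s=(s_0,s_1)$ is a pair of independent Gaussian elements of $\scal$. Almost surely $Z\cong\Sigma$, and in a local frame its \kahler form is at least $dd^c\log|s|^2$.

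Choose $l=\lfloor d^{1/10}\rfloor$ independent uniform points $x_i\in\Sigma$. The expectation of $\sum_{i\ne i'}\|J_{x_i}J_{x_{i'}}^*\|^2$ is $O(l^2/d)$. Hence we can fix the points so that this sum tends to $0$ and their discs are disjoint. By the formula for the relative entropy of Gaussian measures, the joint law of the jets of $s$ at the $x_i$ is then within $o(1)$, in total variation, of the product of its marginals.

Let $t=d^{-1/50}$. At each $x_i$, the event $\{|s(0)|\le t,\ |s'(0)|\ge1\}$ has probability at least $ct^4$. Since $lt^4\to\infty$, at least two of these events occur with probability tending to $1$. The supremum of $|s|$ on each disc has a Gaussian tail, uniformly in $i$. So we may also assume that $|s|\le\log d$ on all the discs.

Consider a disc where the event occurs. On the circle $|\zeta|=\sqrt t$, both $s(\zeta)$ and $\zeta s'(\zeta)$ equal $\zeta s'(0)+o(\sqrt t)$. By Stokes' theorem,
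$$\int_{|\zeta|<\sqrt t}dd^c\log|s|^2=1+o(1)\;.$$
The logarithmic cutoff function equal to $1$ on $|\zeta|\le\sqrt t$ and to $0$ off the disc therefore has $\ncal\ge\frac12$ and $\ecal\le C/\log d$ on $Z$. Two such functions with disjoint supports give $\rho_1(Z)\ge c\log d$. \qed

\section{Almost sure convergence of spectra}

\noindent{\it Proof of Theorem \ref{ensembles}:\/} In the coordinates given by an orthonormal basis of $\scal_N$, Gaussian sections are standard Gaussian linear forms. The variety $X_N=\Phi_N(M)$ has degree $N^m\int_Mc_1(L)^m$. Almost surely $Z_N$ is smooth and maps birationally onto the corresponding linear section of $X_N$. The numbers $\rho_j$ of $X_N$ and of this section are $N\rho_j(M,\ga_N)$ and $N\rho_j(Z_N,\ga_N)$. Apply Theorem \ref{main} with $\de=N^{-2}$, divide by $N$, and use the Borel--Cantelli lemma. No independence between different values of $N$ is needed. \qed

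\bigskip\noindent{\it Proof of Corollary \ref{convergence}:\/} In both cases, Proposition \ref{lip} shows that $\rho_j(M,\ga_N)$ is bounded independently of $j$ and $N$. So the error in Theorem \ref{ensembles} is $O(\log N/N)$. Part (b) follows by applying Proposition \ref{lip} on $M$ and on $Z_N$.

For (a), Proposition \ref{lip} shows that $\rho_j(M,\ga_N)$ is a Cauchy sequence, uniformly in $j$. It also shows that the limit is the same for all sequences of admissible forms whose potentials converge uniformly to $\phi$. We define $\rho_j(T)$ to be this limit, and it remains to check that it is positive.

By Bedford--Taylor theory \cite{BT}, $\ga_N^m\to T^m$ weakly, and $T^m$ has no atoms. Choose $j+1$ smooth functions $f$ with disjoint supports and $\int f^2T^m>0$. For each of them, $\ncal_{\ga_N}(f)$ has a positive limit, while $\ecal_{\ga_N}(f)\le C_f\int\om\wedge\ga_N^{m-1}$ is bounded. Hence $\rho_j(T)>0$. \qed

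\bigskip\noindent{\it Proof of Theorem \ref{compact}:\/} Take $M=\CP^m$, $L=\mathcal O(1)$ and $\om=\om_\FS$. For a polynomial $p$ of degree $\le N$, write $|p|^2_\FS=|p|^2(1+|z|^2)^{-N}$. Then we may take
$$\phi_N=\frac1N\log\sup\big\{|p|_\FS^2:\|p\|_{L^2(\nu)}\le1\big\}\;.$$
Let $\phi$ be the bounded $\om$-plurisubharmonic extension of $2V_K-\log(1+|z|^2)$ to $\CP^m$. By Corollary \ref{convergence}, it suffices to show that $\phi_N\to\phi$ uniformly. Uniform convergence on compact subsets of $\C^m$ is proved in \cite{BS}; we give an argument that includes the hyperplane at infinity.

Fix $\ep>0$. The Bernstein--Markov inequality and the bound $|p|\le e^{NV_K}\sup_K|p|$ give $\phi_N\le\phi+2\ep+O(1/N)$.

For the lower bound, write $\phi$ as a decreasing limit of smooth $\om$-pluri\-sub\-harmonic functions \cite{BK}. By Dini's theorem, one of them is at most $\phi+\ep$ on $K$. By the extremal property of $V_K$, it is at most $\phi+\ep$ everywhere. Multiplying it by a constant slightly less than $1$, we obtain a smooth $u$ with $\om+dd^cu>0$ and $|u-\phi|\le2\ep$.

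By the Bergman kernel asymptotics for this metric \cite{Ze}, for all large $N$ and every $x\in\CP^m$ there is a $p$ with
$$|p(x)|_\FS^2=e^{Nu(x)}\;,\qquad|p|^2_\FS\le2e^{Nu}\ \mbox{ on }\CP^m\;.$$
On $K$ we have $|p|^2=|p|_\FS^2e^{-N\phi}\le2e^{2\ep N}$. Therefore $\phi_N(x)\ge\phi(x)-4\ep-\frac{\log2}N$. \qed

\begin{rem} Theorem \ref{main} is the spectral counterpart of the Lefschetz hyperplane theorem in degree $0$. We do not know whether a similar uniform estimate holds for the Hodge Laplacian on forms of degree less than $\dim Z$. The reduction to curves, on which Lemma \ref{straight} depends, is not available there.
\end{rem}

\end{document}
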